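\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[Large values and zero density below $\sigma=3/4$]{Montgomery's large values conjecture and zeros of the zeta function below $\sigma=3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Montgomery's large values conjecture for Dirichlet polynomials of length $N$ on $[0,T]$ when $T\leq N^{1+c}$ and the values are at least $N^{3/4-c}$, where $c>0$ is an absolute constant. We also prove that the Lindel\"of hypothesis implies a power saving over the density hypothesis for every $\sigma\in(1/\sqrt{2},3/4]$; for example, it implies that $N(\frac34,T)\ll T^{3/7+\epsilon}$. This improves a theorem of Ingham in a range that the theorem of Hal\'asz and Tur\'an does not reach.
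\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $N\geq 1$. By a \emph{Dirichlet polynomial of length $N$} we mean a sum
\[
D(t)=\sum_{N<n\leq 2N}a_nn^{it},\qquad |a_n|\leq 1.
\]
Let $T\geq N$, and let $W\subseteq[0,T]$ be a $1$-separated set on which $|D(t)|\geq V$. Montgomery \cite[p.~142]{MontTen} conjectured that if $V=N^{\sigma}$ with $\sigma>\frac12$ fixed, then
\begin{equation}
\label{eqn:conj}
|W|\ll_{\epsilon}T^{\epsilon}N^2V^{-2}.
\end{equation}
The mean value theorem gives $|W|\ll T^{1+\epsilon}NV^{-2}$, which proves \eqref{eqn:conj} when $T=N^{1+o(1)}$. The method of Hal\'asz and Montgomery \cite{Mont69} proves \eqref{eqn:conj} when $V\geq N^{1/2}T^{1/4+\epsilon}$. It has been refined many times (e.g., by Jutila \cite{Jutila}, Heath-Brown \cite{HB}, and Bourgain \cite{Bourgain00}), always for $\sigma>\frac34$.

Guth and Maynard \cite{GM} were the first to improve on the mean value theorem for $\sigma\leq\frac34$. When $\sigma=\frac34$ and $T^{5/6}\leq N\leq T$, their method yields $|W|\ll T^{1/2+\epsilon}$, whereas \eqref{eqn:conj} predicts $N^{1/2+\epsilon}$. To our knowledge, \eqref{eqn:conj} has not been proved for any $\sigma\leq\frac34$ and $T=N^{\tau}$ with $\tau>1$; see the survey \cite{Guth}. We prove it in a neighborhood of $(\sigma,\tau)=(\frac34,1)$, and without the factor $T^{\epsilon}$.

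\begin{theorem}
\label{thm:LV}
There exists an absolute constant $c>0$ with the following property. Let $D$ be a Dirichlet polynomial of length $N$, let $T\leq N^{1+c}$, and let $V\geq N^{3/4-c}$. If $W\subseteq[0,T]$ is $1$-separated and $|D(t)|\geq V$ for all $t\in W$, then $|W|\ll N^2V^{-2}$.
\end{theorem}

\begin{remark}
The order of magnitude $N^2V^{-2}$ is attained \cite[Section 1.1]{GM}. Also, the theorem is false if $|a_n|\leq1$ is relaxed to $\sum|a_n|^2\leq N$. Indeed, following Bourgain \cite{Bourgain91}, let $a_n=T^{1/4}$ on an interval of length $NT^{-1/2}/10$ and $a_n=0$ elsewhere. Then $|D(t)|\gg NT^{-1/4}$ at $\gg T^{3/2}/N$ points, which is too many by a factor of $T/N$. Examples of this kind link \eqref{eqn:conj} to the Kakeya problem \cite[Section 9]{Guth}.
\end{remark}

\begin{remark}
Suppose that $T=N^{\tau}$ and $V=N^{\sigma}$, where $\tau\geq1$ and $\frac34-c<\sigma<1$ are fixed. If we apply Theorem \ref{thm:LV} to the dyadic pieces of $D^k$ with $k=\lceil\tau/(1+c)\rceil$, then we obtain $|W|\ll N^{k(2-2\sigma)+\epsilon}$. For all large $\tau$, this saves a power over $T^{2-2\sigma}$.
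\end{remark}

The same threshold appears in the distribution of zeros of $\zeta(s)$. Let $N(\sigma,T)$ count the zeros $\beta+i\gamma$ with $\beta\geq\sigma$ and $|\gamma|\leq T$, with multiplicity. The Lindel\"of hypothesis (LH) asserts that $\zeta(\frac12+it)\ll_{\epsilon}(1+|t|)^{\epsilon}$. In 1937, Ingham \cite{Ingham} proved that LH implies the density hypothesis
\begin{equation}
\label{eqn:DH}
N(\sigma,T)\ll T^{2(1-\sigma)+\epsilon},\qquad \tfrac12\leq\sigma\leq1.
\end{equation}
In 1969, Hal\'asz and Tur\'an \cite{HT} proved that LH implies $N(\sigma,T)\ll T^{\epsilon}$ for each $\sigma>\frac34$. These appear to be the strongest bounds known under LH (see \cite[Theorem 46]{TTY}, and \cite{Pintz} for related recent work). In particular, the exponent in \eqref{eqn:DH} has not been lowered for any $\sigma\leq\frac34$. Our second theorem lowers it in an explicit range.

\begin{theorem}
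\label{thm:ZDE}
Assume LH. If $\frac{1}{\sqrt2}\leq\sigma\leq\frac34$ and $\epsilon>0$, then
\[
N(\sigma,T)\ll_{\epsilon}T^{A(\sigma)(1-\sigma)+\epsilon},\qquad A(\sigma):=\frac{6(1-\sigma)}{2-3\sigma+2\sigma^2}.
\]
\end{theorem}

We have that $A(\sigma)<2$ for $\sigma>1/\sqrt2=0.7071\ldots$, and $A(\frac34)=\frac{12}{7}$. Thus the exponent $\frac12$ in \eqref{eqn:DH} at $\sigma=\frac34$ becomes $\frac37$. Theorem \ref{thm:LV} is unconditional, but its constant $c$ depends on Bourgain's discretized projection theorem, and we have not computed it. The full conjecture \eqref{eqn:conj} remains open.

\subsection*{Outline of the paper}

Section \ref{sec:aux} collects auxiliary results. After duality and Poisson summation, Theorem \ref{thm:LV} becomes a question about bilinear forms on $W$ with the kernel $e^{i(t-t')\log(t-t')}$. Section \ref{sec:translates} provides two tools for studying these forms. The first is a spacing argument in the style of Bombieri and Iwaniec \cite{BI}, and the second is a consequence of the projection theorem. The idea that additive energy and sum-product estimates can beat the $L^2$ bound for an oscillatory kernel on a sparse set is due to Dyatlov and Zahl \cite{DZ} and Bourgain and Dyatlov \cite{BD}. We prove Theorem \ref{thm:LV} in Section \ref{sec:proofLV}.

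Sections \ref{sec:detect} and \ref{sec:proofZDE} prove Theorem \ref{thm:ZDE} and are independent of Sections \ref{sec:translates} and \ref{sec:proofLV}. Under LH, zeros are detected by Dirichlet polynomials of every length at once. In Section \ref{sec:detect}, we combine this with an argument of Stein--Tomas type \cite{Tomas} to bound their additive energy, a quantity that Heath-Brown \cite{HBenergy} introduced to this subject. Section \ref{sec:proofZDE} inserts this bound into a variant of the cubic trace method of Guth and Maynard \cite{GM}. Our variant uses two different lengths; a trace that mixes lengths also appears in \cite{Mixed}.

\section{Auxiliary results}
\label{sec:aux}

We write $e(x)=e^{2\pi ix}$ and $\widehat{F}(\tau)=\int F(u)e^{-i\tau u}\,du$. We fix a smooth function $w$ such that $\mathbf{1}_{[1,2]}\leq w\leq\mathbf{1}_{[1/2,3]}$.

\subsection{Poisson summation}

Define $K_N(t)=\sum_nw(n/N)n^{it}$ and $I_m(t)=\int w(x/N)x^{it}e(-mx)\,dx$. By Poisson summation,
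\[
K_N(t)=I_0(t)+K_N^*(t),\qquad K_N^*(t):=\sum_{m\neq0}I_m(t).
\]
Note that $K_N^*(-t)=\overline{K_N^*(t)}$, and that $I_0(t)\ll_BN(1+|t|)^{-B}$ for all $B\geq 0$.

\begin{lemma}
\label{lem:stationary}
Let $\omega(s)=s^{1/2}w(s)$. If $t\geq0$, then
\[
K_N^*(t)=e^{-i\pi/4}\sum_{m\geq1}\Big(\frac Nm\Big)^{1/2}\omega\Big(\frac{t}{2\pi mN}\Big)\Big(\frac{t}{2\pi em}\Big)^{it}+O(N^{-1/2}).
\]
In particular, $K_N^*(t)\ll1+|t|^{1/2}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
If $t/(2\pi mN)\notin[\frac14,4]$, then two integrations by parts give $I_m(t)\ll m^{-2}N^{-1}$. Otherwise,
\[
I_m(t)=\Big(\frac{t}{2\pi m}\Big)^{1+it}\int w\Big(\frac{tv}{2\pi mN}\Big)e^{it(\log v-v)}\,dv.
\]
By stationary phase, the integral equals $e^{-it-i\pi/4}(2\pi/t)^{1/2}w(t/(2\pi mN))+O(t^{-3/2})$. The resulting error in $I_m(t)$ is $O(m^{-3/2}N^{-1/2})$, and we sum over $m$.
\end{proof}

\subsection{Mean values}

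If $W$ is finite and $1$-separated and $I$ is an interval of length $O(1)$, then
\begin{equation}
\label{eqn:L2}
\int_I\Big|\sum_{t\in W}c_te^{itu}\Big|^2du\ll\sum_{t\in W}|c_t|^2.
\end{equation}
This follows upon majorizing $\mathbf{1}_I$ by a nonnegative function whose Fourier transform is supported in $[-1,1]$. We also require a discrete fourth moment bound.

\begin{lemma}
\label{lem:fourth}
Let $S\Lambda\geq1$, and let $\mathcal{S}$ be a $\Lambda^{-1}$-separated subset of an interval of length $S$. If the real numbers $\lambda_j$ lie in an interval of length $\Lambda$ and $|b_j|\leq1$, then
\[
\sum_{s\in\mathcal{S}}\Big|\sum_jb_je^{is\lambda_j}\Big|^4\ll S\Lambda\cdot\#\{(j_1,j_2,j_3,j_4)\colon|\lambda_{j_1}+\lambda_{j_2}-\lambda_{j_3}-\lambda_{j_4}|\leq S^{-1}\}.
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda_j\in[0,\Lambda]$. Let $F(s)=(\sum_jb_je^{is\lambda_j})^2$. For an interval $I$ of length $2S$, Gallagher's inequality \cite[Chapter 1]{MontTopics} gives $\sum_{s\in\mathcal{S}}|F(s)|^2\ll\int_I(\Lambda|F|^2+\Lambda^{-1}|F'|^2)$. We majorize $\mathbf{1}_I$ by a nonnegative function of integral $O(S)$ whose Fourier transform is supported in $[-S^{-1},S^{-1}]$, and then we expand the squares.
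\end{proof}

\subsection{The projection theorem}

Let $\cN_{\delta}(A)$ be the least number of balls of radius $\delta$ that cover $A$, and let $\pi_{\ell}$ be the orthogonal projection onto a line $\ell\subseteq\R^2$ through the origin. The next result is due to Bourgain \cite{Bourgain10}. We quote the planar case of \cite[Theorem 1]{He}.

\begin{lemma}
\label{lem:projection}
Given $0<\alpha<2$ and $\kappa>0$, there exists $\epsilon_1>0$ such that the following holds for all sufficiently small $\delta>0$. Let $A$ be a subset of the unit disc, and let $\mu$ be a probability measure on the set of lines through the origin. Suppose that $\cN_{\delta}(A)\geq\delta^{-\alpha+\epsilon_1}$. Suppose also that for all $\rho\geq\delta$,
\begin{enumerate}[\rm(a)]
\item $\cN_{\delta}(A\cap B)\leq\delta^{-\epsilon_1}\rho^{\kappa}\cN_{\delta}(A)$ for every disc $B$ of radius $\rho$, and
\item the lines within angle $\rho$ of any given line have measure at most $\delta^{-\epsilon_1}\rho^{\kappa}$.
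\end{enumerate}
Then, for all $\ell$ outside a set of measure at most $\delta^{\epsilon_1}$, every $A'\subseteq A$ with $\cN_{\delta}(A')\geq\delta^{\epsilon_1}\cN_{\delta}(A)$ satisfies $\cN_{\delta}(\pi_{\ell}A')\geq\delta^{-\alpha/2-\epsilon_1}$.
\end{lemma}

\section{Multiplicative energy of translates}
\label{sec:translates}

Both results in this section express the principle that the translates $x-Y$ of a set $Y$ cannot all have multiplicative structure.

\subsection{Well-spaced sets}

For the following sum, the trivial bound and the $L^2$ bound are both $O(H)$.

\begin{lemma}
\label{lem:bilinear}
Let $H\geq2$, and let $X\subseteq[0,1]$ and $Y\subseteq\R$ be $H^{-1/2}$-separated. If $|a_x|,|b_y|\leq1$, then
\[
\sum_{x\in X}\sum_{y\in Y}a_xb_y\,\omega(x-y)e^{iH(x-y)\log(x-y)}\ll H^{19/20}.
\]
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Set $\Phi(s)=s\log s$, $\ell=H^{-21/80}$, and $n=\ell H^{1/2}$, so that $1\leq n\leq\ell^{-1}$. Write $x=j\ell+p$ and $y=k\ell-q$ with $j,k\in\Z$ and $p,q\in[0,\ell)$, and put $z=(j-k)\ell$. Only $z\in[\frac13,3]$ contributes, so $j$ and $k$ take $O(\ell^{-1})$ values. For fixed $j$ and $k$, the variables $p$ and $q$ take $O(n)$ values. We have that $\omega(x-y)=\omega(z)+O(\ell)$ and
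\[
\Phi(z+p+q)=\Phi(z+p)+\Phi(z+q)-\Phi(z)+z\log\Big(1+\frac pz\Big)\log\Big(1+\frac qz\Big)+O(\ell^4).
\]
Indeed, the left side and the main terms agree when $pq=0$, and their mixed partial derivatives in $p$ and $q$ differ by $O(pq)$. The error terms contribute $O(H(\ell+H\ell^4))=O(H^{19/20})$. It remains to bound $\sum_{j,k}S_{jk}$, where
\[
S_{jk}=\sum_p\Big|\sum_qb_{jk}(q)\exp\Big(iHz\log\Big(1+\frac pz\Big)\log\Big(1+\frac qz\Big)\Big)\Big|,\qquad|b_{jk}(q)|\leq1.
\]

The points $Hz\log(1+p/z)$ lie in $[0,H\ell]$ and have gaps $\gg H^{1/2}$. By H\"older's inequality and Lemma \ref{lem:fourth} with $S=H\ell$ and $\Lambda=3\ell$, we have that $S_{jk}^4\ll n^3H\ell^2E_{jk}$, where $E_{jk}$ counts the quadruples such that $(z+q_1)(z+q_2)-(z+q_3)(z+q_4)\ll(H\ell)^{-1}$. With $s=q_1+q_2-q_3-q_4$, this condition reads
\begin{equation}
\label{eqn:spacing}
(z+q_3)s+(q_1-q_3)(q_2-q_3)\ll(H\ell)^{-1}.
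\end{equation}

Fix $k$. Since \eqref{eqn:spacing} forces $s\ll\ell^2+(H\ell)^{-1}=o(H^{-1/2})$, the value of $q_4$ is determined by $q_1,q_2,q_3$, independently of $j$. Let $\Delta=|(q_1-q_3)(q_2-q_3)|$. The number of $j$ satisfying \eqref{eqn:spacing} is always $O(\ell^{-1})$. If $\Delta$ exceeds a large multiple of $(H\ell)^{-1}$, then $|s|\gg\Delta$, so $z$ is confined to an interval of length $O((H\ell\Delta)^{-1})$. Hence there are $O(1+(H\ell^2\Delta)^{-1})$ values of $j$ whenever $\Delta\neq0$. Since $\sum_{q\neq q_3}|q-q_3|^{-1}\ll H^{1/2}\log H$, it follows that
\[
\sum_jE_{jk}\ll n^2\ell^{-1}+n^3+n\ell^{-2}(\log H)^2\ll n\ell^{-2}(\log H)^2.
\]
Therefore $\sum_{j,k}S_{jk}^4\ll n^4H\ell^{-1}(\log H)^2$. By H\"older's inequality,
\[
\sum_{j,k}S_{jk}\ll(H/\ell)^{3/4}(\log H)^{1/2}=H^{303/320}(\log H)^{1/2}\ll H^{19/20}.\qedhere
\]
\end{proof}

\subsection{Non-concentrated sets}

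\begin{lemma}
\label{lem:translates}
There exists an absolute constant $\epsilon_0>0$ such that the following holds for all sufficiently small $\delta>0$. Let $X,Y\subseteq[0,1]$ be nonempty and $\delta$-separated, with $|Y|\leq\delta^{-49/50}$. Suppose that for every interval $I$ of length $\rho\in[\delta,1]$,
\[
|X\cap I|\leq\delta^{-\epsilon_0}\rho^{1/4}|X|,\qquad|Y\cap I|\leq\delta^{-\epsilon_0}\rho^{1/4}|Y|.
\]
Call $x\in X$ exceptional if at least $\delta^{\epsilon_0}|Y|^3$ quadruples $(y_1,y_2,y_3,y_4)\in Y^4$ satisfy
\begin{equation}
\label{eqn:quadruple}
\min_j|x-y_j|\geq\delta^{\epsilon_0},\qquad|(x-y_1)(x-y_2)-(x-y_3)(x-y_4)|\leq\delta^{1-\epsilon_0}.
\end{equation}
Then at most $\delta^{\epsilon_0}|X|$ points of $X$ are exceptional.
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon_0$ and $\lambda=\delta^{20\epsilon}$. The constants in the exponents $O(\epsilon)$ below are absolute. The set $P=\{(y,y')\in Y^2\colon|y-y'|\geq\lambda\}$ has at least $|Y|^2/2$ elements. Define
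\[
\Psi(y,y')=\frac{\lambda}{2(y-y')}(1,y),\qquad A=\Psi(P).
\]
Then $A$ lies in the unit disc. The inverse map $(a,b)\mapsto(b/a,(b-\lambda/2)/a)$ is $O(\lambda^{-2})$-Lipschitz on $A$, because $|a|\geq\lambda/2$ there. Consequently, $\cN_{\delta}(A')\geq\delta^{O(\epsilon)}|A'|$ for all $A'\subseteq A$, and a disc of radius $\rho\in[\delta,1]$ contains at most $\delta^{-O(\epsilon)}\rho^{1/2}|Y|^2$ points of $A$. For $x\in X$, set $\pi_x(a,b)=xa-b$. Up to a factor in $[1,\sqrt2]$, this is the orthogonal projection onto the line spanned by $(x,-1)$, and
\[
\pi_x\Psi(y,y')=\frac{\lambda(x-y)}{2(y-y')}.
\]

Let $x$ be exceptional. In \eqref{eqn:quadruple}, any three of the $y_j$ leave $O(\delta^{-2\epsilon})$ choices for the fourth. Thus only $O(\delta^{-3\epsilon}\lambda^{1/4}|Y|^3)=O(\delta^{2\epsilon}|Y|^3)$ solutions have $|y_1-y_3|<\lambda$ or $|y_2-y_4|<\lambda$. Each of the other solutions satisfies
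\[
|\pi_x\Psi(y_1,y_3)-\pi_x\Psi(y_4,y_2)|=\frac{\lambda\,|(x-y_1)(x-y_2)-(x-y_3)(x-y_4)|}{2\,|y_1-y_3|\,|y_4-y_2|}\leq\delta^{1-21\epsilon}.
\]
Partition $\R$ into intervals $I$ of length $\delta^{1-21\epsilon}$, and let $r_I$ count the $(y,y')\in P$ such that $|x-y|\geq\delta^{\epsilon}$ and $\pi_x\Psi(y,y')\in I$. We have shown that $\sum_Ir_I^2\gg\delta^{\epsilon}|Y|^3$. Clearly $\sum_Ir_I\leq|Y|^2$. Also $r_I\leq\delta^{-O(\epsilon)}|Y|$, since for fixed $y$ the map $y'\mapsto\pi_x\Psi(y,y')$ multiplies distances by at least $\lambda\delta^{\epsilon}/2$. At most $\delta^{-2\epsilon}|Y|$ intervals have $r_I\geq\delta^{2\epsilon}|Y|$, and the other intervals contribute at most $\delta^{2\epsilon}|Y|^3$ to $\sum_Ir_I^2$. The points of $A$ that project into the former intervals therefore form a set $A_x$ with
\begin{equation}
\label{eqn:smallproj}
\cN_{\delta}(A_x)\geq\delta^{O(\epsilon)}|Y|^2,\qquad\cN_{\delta}(\pi_xA_x)\leq\delta^{-O(\epsilon)}|Y|.
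\end{equation}

Write $|Y|^2=\delta^{-\alpha'}$. Our hypotheses (with $\rho=\delta$) give $\alpha'\in[\frac14,\frac{49}{25}]$. Let $\epsilon_1(\alpha)$ be as in Lemma \ref{lem:projection} with $\kappa=\frac14$. By compactness, there is a fixed finite subset of $[\frac14,\frac{49}{25}]$ that always contains an $\alpha$ with $|\alpha-\alpha'|<\epsilon_1(\alpha)/2$. Choose $\epsilon$ to be small compared with these finitely many values of $\epsilon_1$. Then Lemma \ref{lem:projection} applies to $A$ and the uniform measure on the lines spanned by $(x,-1)$ with $x\in X$. Since $\delta^{-\alpha/2-\epsilon_1}\geq\delta^{-3\epsilon_1/4}|Y|$, the bounds \eqref{eqn:smallproj} can hold for at most $\delta^{\epsilon_1}|X|$ values of $x$.
\end{proof}

\section{Proof of Theorem \ref{thm:LV}}
\label{sec:proofLV}

We will prove the following dual statement. The hypothesis $|a_n|\leq1$ is reflected in the fact that it concerns an $\ell^1$ norm.

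\begin{proposition}
\label{prop:dual}
There exists an absolute constant $\eta>0$ such that if $W\subseteq[0,N^{1+\eta}]$ is $1$-separated, $|W|\leq N^{1/2+\eta}$, and $|c_t|\leq1$, then
\[
\sum_{N<n\leq2N}\Big|\sum_{t\in W}c_tn^{it}\Big|\ll N|W|^{1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:LV}]
Let $c=\eta/3$. The result is trivial for bounded $N$. Let $W'\subseteq W$ have $\min\{|W|,\lfloor N^{1/2+\eta}\rfloor\}$ elements, and choose $c_t$ so that $c_tD(t)=|D(t)|$. Proposition \ref{prop:dual} gives $|W'|V\leq\sum_{t\in W'}c_tD(t)\ll N|W'|^{1/2}$. Hence $|W'|\ll N^2V^{-2}\leq N^{1/2+2\eta/3}$, which forces $W'=W$ when $N$ is large.
\end{proof}

\subsection{Notation and first reductions}

The following conventions hold for the rest of this section:
\begin{enumerate}[(i)]
\item $J>2/\epsilon_0$ is a fixed integer, $\eta$ is small in terms of $J$, and $N$ is large in terms of $\eta$;
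\item $F\lesssim G$ means that $F\ll_{\eta}N^{C\eta}G$ for an absolute constant $C$;
\item $T=N^{1+\eta}$, $L=N^{1/2}$, and $\delta=L/T$;
\item $W_j=W\cap[jL,(j+1)L)$, $g_j(x)=\sum_{t\in W_j}c_tx^{it}$, and $g=\sum_jg_j$.
\end{enumerate}
By the Cauchy--Schwarz inequality, Poisson summation, and \eqref{eqn:L2},
\begin{equation}
\label{eqn:global}
\Big(\sum_{N<n\leq2N}|g(n)|\Big)^2\ll N\sum_nw\Big(\frac nN\Big)|g(n)|^2\ll N^2|W|+N\Big|\sum_{t,t'\in W}c_t\overline{c_{t'}}K_N^*(t-t')\Big|.
\end{equation}
The last term is $O(N|W|^2T^{1/2})$ by Lemma \ref{lem:stationary}, which settles the case $|W|\leq N^{1/2-2\eta}$. Thus it suffices to prove that
\begin{equation}
\label{eqn:goal}
\sum_{N<n\leq2N}|g(n)|\ll N|W|^{1/2}+N^{5/4-\eta}.
\end{equation}

Let $\rho_{\nu}=\delta^{\nu/J}$. For $1\leq\nu\leq J$, call an interval $[a\rho_{\nu}T,(a+1)\rho_{\nu}T)$ with $a\in\Z$ \emph{heavy} if it contains more than $\rho_{\nu}^{1/4}L$ points of $W$. There are at most $N^{\eta}\rho_{\nu}^{-1/4}$ heavy intervals for each $\nu$. Sort the points of $W$ that lie in a heavy interval by the least such $\nu$. Sort the remaining points into two classes, according to whether or not their interval $[jL,(j+1)L)$ contains more than $N^{1/50}$ remaining points. Every $\rho\in[\delta,1]$ satisfies $\rho\leq\rho_{\nu}\leq\delta^{-1/J}\rho$ for some $0\leq\nu\leq J$. By the triangle inequality, it therefore suffices to prove \eqref{eqn:goal} in each of the following cases.
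\begin{enumerate}[(A)]
\item We have that $|W_j|\leq N^{1/50}$ for all $j$.
\item For some $\rho\in[\delta,\delta^{1/J}]$, the set $W$ is covered by at most $N^{\eta}\rho^{-1/4}$ intervals of length $\rho T$.
\item Every nonempty $W_j$ has more than $N^{1/50}$ elements, and for all $\rho\in[\delta,1]$, every interval of length $\rho T$ contains $\lesssim\delta^{-1/J}\rho^{1/4}L$ points of $W$.
\end{enumerate}

\subsection{Case (A)}

We insert Lemma \ref{lem:stationary} into \eqref{eqn:global}. The error term contributes $\lesssim N^{1/2}$ to the double sum, and only $m\ll N^{\eta}$ occur. By conjugation, we may restrict to $t>t'$. Fix $m$, and set $H=2\pi mN$. If $t-t'=Hs$, then
\[
\Big(\frac{t-t'}{2\pi em}\Big)^{i(t-t')}=\Big(\frac Ne\Big)^{it}\Big(\frac Ne\Big)^{-it'}e^{iHs\log s}.
\]
We can partition $W$ into $\lesssim N^{1/50}$ sets, each of which is $H^{1/2}$-separated and lies in an interval of length $H$. After rescaling, Lemma \ref{lem:bilinear} applies to each pair of these sets. Hence the double sum in \eqref{eqn:global} is $\lesssim N^{1/2+2/50+19/20}=N^{3/2-1/100}$, and \eqref{eqn:goal} follows.

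\subsection{Localization}

For the other two cases, fix a smooth $\psi\geq0$ supported in $[-1,1]$ such that $\sum_{k\in\Z}\psi(x-k)=1$. Put $\psi_k(x)=\psi(x/L-k)$, and let $\cK$ be the set of $k$ such that $\psi_k$ is not identically zero on $[N,2N]$. Then $k\asymp L$ on $\cK$, and
\begin{equation}
\label{eqn:columns}
\sum_{N<n\leq2N}|g(n)|\ll\sum_{k\in\cK}(LQ_k)^{1/2},\qquad Q_k:=\sum_n\psi_k(n)|g(n)|^2.
\end{equation}
Say that a triple $(j,j',m)$ \emph{resonates} with $k$ if $m\neq0$, the sets $W_j$ and $W_{j'}$ are nonempty, and $|j-j'-2\pi mk|\leq N^{2\eta}$. This forces $m\ll N^{\eta}$. We claim that
\begin{equation}
\label{eqn:local}
Q_k\leq\int\psi_k|g|^2+A_k+O(1),\qquad A_k:=\sum_{(j,j',m)\text{ resonates with }k}\int\psi_k|g_jg_{j'}|.
\end{equation}
Indeed, $Q_k=\sum_m\int\psi_k(x)|g(x)|^2e(-mx)\,dx$ by Poisson summation. After the substitution $x=L(k+s)$, the term with $t\in W_j$ and $t'\in W_{j'}$ has phase $(t-t')\log(k+s)-2\pi mLs$, up to a constant. On $|s|\leq1$, the derivative of this phase is $(L/k)(j-j'-2\pi mk)+O(N^{\eta})$, and its higher derivatives are $O(N^{\eta})$. If $m\neq0$ and there is no resonance, then integration by parts bounds this term by $O_B(L|j-j'-2\pi mk|^{-B})$ for every $B$. These terms contribute $O(1)$ in total, which proves \eqref{eqn:local}.

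By \eqref{eqn:L2}, \eqref{eqn:local}, and the Cauchy--Schwarz inequality, every $\cK'\subseteq\cK$ satisfies
\begin{equation}
\label{eqn:subset}
\sum_{k\in\cK'}(LQ_k)^{1/2}\ll N|W|^{1/2}+\Big(N\sum_{k\in\cK'}A_k\Big)^{1/2}.
\end{equation}

\subsection{Case (B)}

Let $\cK_1$ be the set of $k\in\cK$ with which some triple resonates. If $k\in\cK_1$, then $2\pi mkL$ is within $O(N^{2\eta}L)$ of $W-W$ for some nonzero $m\ll N^{\eta}$. Since $W-W$ is covered by $\lesssim\rho^{-1/2}$ intervals of length $2\rho T\geq L$, we have that $|\cK_1|\lesssim\rho^{1/2}L\leq N^{-1/(4J)}L$. Thus $|\cK_1|\leq N^{-2\eta}L$ by (i). The dual form of the discrete mean value theorem \cite[Theorem 9.4]{IK} gives $\sum_{k\in\cK}Q_k\ll T|W|\log N$, so
\[
\sum_{k\in\cK_1}(LQ_k)^{1/2}\ll(N^{1-2\eta}T|W|\log N)^{1/2}\ll N|W|^{1/2}.
\]
Since $A_k=0$ for $k\notin\cK_1$, the bound \eqref{eqn:goal} follows from \eqref{eqn:columns} and \eqref{eqn:subset}.

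\subsection{Case (C)}

By \eqref{eqn:columns} and \eqref{eqn:subset}, it suffices to prove that $\sum_{k\in\cK}A_k\leq N^{3/2-2\eta}$. Suppose otherwise. If $(j,j',m)$ resonates with $k$, then $\psi_k$ is supported in the set of $x\in[N/2,3N]$ such that
\begin{equation}
\label{eqn:resonant}
|j-j'-2\pi mx/L|\leq N^{3\eta}.
\end{equation}
This set has measure $\lesssim L$. Let $\mu_m(j,j')$ be the maximum of $|g_jg_{j'}|$ on it, or zero if it is empty. By the pigeonhole principle, there exist $m\neq0$ and powers of two $n_1,n_2\geq N^{1/50}/2$ such that
\[
\sum_{j\in\cX}\sum_{j'\in\cY}\mu_m(j,j')\gtrsim N,\qquad\cX:=\{j\colon n_1\leq|W_j|<2n_1\},\quad\cY:=\{j\colon n_2\leq|W_j|<2n_2\}.
\]
Since we may replace $(j,j',m)$ with $(j',j,-m)$, we may assume that $n_1\geq n_2$. Now, $\mu_m(j,j')\leq4n_1n_2$, while $n_1|\cX|$ and $n_2|\cY|$ are at most $N^{\eta}L$. It follows that
\begin{equation}
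\label{eqn:sizes}
n_1|\cX|\gtrsim L,\qquad n_2|\cY|\gtrsim L.
\end{equation}
It also follows that there are $\gtrsim|\cX|$ indices $j\in\cX$ for each of which $\mu_m(j,j')\gtrsim n_1n_2$ holds for $\gtrsim|\cY|$ indices $j'\in\cY$.

Fix such a $j$. For each such $j'$, there is a point $x_{j'}\in[N/2,3N]$ satisfying \eqref{eqn:resonant} and $|g_j(x_{j'})|\gtrsim n_1$. Let $E_j$ count the quadruples of these indices such that $|\log(x_{j_1}x_{j_2}/(x_{j_3}x_{j_4}))|\leq L^{-1}$. We choose suitable $b_{j'}$ of modulus one and apply H\"older's inequality and Lemma \ref{lem:fourth} with $S=L$ and $\Lambda=2$. This gives
\[
n_1|\cY|\lesssim\sum_{j'}b_{j'}g_j(x_{j'})\leq\sum_{t\in W_j}\Big|\sum_{j'}b_{j'}x_{j'}^{it}\Big|\ll n_1^{3/4}(LE_j)^{1/4}.
\]
Since $n_1\geq n_2$, we deduce from \eqref{eqn:sizes} that $E_j\gtrsim n_1|\cY|^4/L\gtrsim|\cY|^3$.

Set $X=\delta\cX$ and $Y=\delta\cY$. These are $\delta$-separated subsets of $[0,1]$, and $|Y|\leq2N^{1/2+\eta-1/50}\leq\delta^{-49/50}$. By (C) and \eqref{eqn:sizes}, an interval of length $\rho\in[\delta,1]$ contains a proportion $\lesssim\delta^{-1/J}\rho^{1/4}$ of either set. By \eqref{eqn:resonant},
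\[
\delta j-\delta j'=2\pi mx_{j'}/T+O(\delta N^{3\eta}),
\]
and in particular $|\delta j-\delta j'|\geq N^{-\eta}$. Therefore, each quadruple counted by $E_j$ satisfies
\[
(\delta j-\delta j_1)(\delta j-\delta j_2)-(\delta j-\delta j_3)(\delta j-\delta j_4)\lesssim\delta.
\]
By (i), the sets $X$ and $Y$ satisfy the hypotheses of Lemma \ref{lem:translates}, and each of our $\gtrsim|X|$ points $\delta j$ is exceptional. This contradicts that lemma and completes the proof of Proposition \ref{prop:dual}.\qed

\section{Zero detection under the Lindel\"of hypothesis}
\label{sec:detect}

From now on, we assume LH and use the following conventions:
\begin{enumerate}[(i)]
\item $\frac{1}{\sqrt2}\leq\sigma\leq\frac34$, $\epsilon>0$ is small, and $T$ is large in terms of $\epsilon$;
\item $F\lesssim G$ means that $F\ll_{\epsilon}T^{C\epsilon}G$ for an absolute constant $C$;
\item a quantity is \emph{negligible} if it is $O_{B,\epsilon}(T^{-B})$ for all $B$;
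\item $R=|W|$ and $E(W)=\#\{(t_1,t_2,t_3,t_4)\in W^4\colon|t_1-t_2+t_3-t_4|\leq1\}$.
\end{enumerate}
Let $\phi$ be a fixed smooth function with compact support in $(0,\infty)$. By Mellin inversion and a contour shift to the critical line, LH implies that for $M\geq1$ and $t\in\R$,
\begin{equation}
\label{eqn:LH}
\sum_n\phi\Big(\frac nM\Big)n^{it}=\int\phi\Big(\frac xM\Big)x^{it}\,dx+O_{\epsilon}(M^{1/2}(1+|t|)^{\epsilon}).
\end{equation}
In particular, $K_N^*(t)\ll N^{1/2}(1+|t|)^{\epsilon}$.

\subsection{Polynomials of every length}

\begin{lemma}
\label{lem:detect}
There exists a $T^{\epsilon}$-separated set $W\subseteq[0,T]$ with $N(\sigma,T)\lesssim1+|W|$ and the following property. For every $N\in[1,T^2]$, there exists a Dirichlet polynomial $D_N$ of length $N$ such that
\begin{equation}
\label{eqn:all}
|D_N(t)|\gtrsim N^{\sigma}\quad\text{for all }t\in W.
\end{equation}
\end{lemma}

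\begin{proof}
We use the classical zero detector \cite[Chapter 12]{MontTopics}. Let $X=T^{\epsilon}$, $Y=T^{10\epsilon}$, and $b_n=\sum_{d|n,\,d\leq X}\mu(d)$. Let $\rho=\beta+i\gamma$ be a zero with $\beta\geq\sigma$ and $(\log T)^2\leq\gamma\leq T$. Then
\[
\sum_{n\geq1}b_nn^{-\rho}e^{-n/Y}=\frac{1}{2\pi i}\int_{2-i\infty}^{2+i\infty}\zeta(\rho+z)\sum_{d\leq X}\frac{\mu(d)}{d^{\rho+z}}\,Y^z\Gamma(z)\,dz.
\]
We shift the contour to $\mathrm{Re}(z)=\frac12-\beta$. There is no pole at $z=0$, and the residue at $z=1-\rho$ is $O(T^{-1})$. By LH, the new integral is $O(T^{\epsilon}X^{1/2}Y^{-1/5})=o(1)$. Since $b_1=1$ and $b_n=0$ for $1<n\leq X$, it follows that
\[
\sum_{X<n\leq T^{11\epsilon}}b_nn^{-\beta-i\gamma}e^{-n/Y}=-1+o(1).
\]
This remains true if we round $\beta$ up to a multiple $\beta'$ of $T^{-11\epsilon}$.

Split the range of $n$ into $O((\log T)^2)$ intervals, each contained in $(N_0,N_0(1+1/\log T)]$ for some $N_0\in[T^{\epsilon},T^{11\epsilon}]$. Recall that each unit interval contains $O(\log T)$ ordinates. By the pigeonhole principle, there exist one value $\beta'$, one interval $I$, and a $T^{\epsilon}$-separated set $W$ of ordinates such that $N(\sigma,T)\lesssim1+|W|$ and
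\[
F(t):=\sum_{n\in I}b_ne^{-n/Y}(N_0/n)^{\beta'}n^{it}\quad\text{satisfies}\quad|F(t)|\gg N_0^{\sigma}(\log T)^{-2}\quad\text{for }t\in W.
\]
Given $N$, let $k$ be the largest positive integer with $N_0^k\leq N/4$, or let $k=0$ if there is none. Then $k\leq2/\epsilon$. If $q=\lfloor N/N_0^k\rfloor+1$, then the coefficients of $q^{it}F(t)^k$ are supported on $(N,2N]$, and they are $O_{\epsilon}(T^{\epsilon})$ by the divisor bound. Since $N_0^k\geq N/(4N_0)$, a suitable multiple of $q^{it}F(t)^k$ satisfies \eqref{eqn:all}.
\end{proof}

\subsection{Additive energy}

\begin{proposition}
\label{prop:energy}
If $W\subseteq[0,T]$ is $1$-separated and satisfies \eqref{eqn:all} for every $N\in[1,T^2]$, then $E(W)\lesssim R^{4-1/(2-2\sigma)}$.
\end{proposition}

\begin{proof}
Let $f(u)=\sum_{t\in W}e^{itu}$. Let $U\subseteq[-1,1]$ have measure $|U|\geq2T^{-2}$, and set $N=2/|U|$. If $a_n$ are the coefficients of $D_N$, then
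\[
f(u)=\sum_{N<n\leq2N}a_nh(u+\log n),\qquad h(u):=\sum_{t\in W}\frac{e^{itu}}{D_N(t)}.
\]
Let $G(u)=|h(u)|\chi(u-\log N)$, where $\chi\geq0$ is a fixed smooth compactly supported function equal to one on $[-2,3]$. By \eqref{eqn:L2} and \eqref{eqn:all}, we have that $\|G\|_1+\|G\|_2+T^{-1}\|G'\|_2\lesssim R^{1/2}N^{-\sigma}$. Fourier inversion gives
\[
\int_U|f|\leq\sum_nw\Big(\frac nN\Big)\int_UG(u+\log n)\,du=\frac{1}{2\pi}\int\widehat{G}(\tau)\overline{\widehat{\mathbf{1}_U}(\tau)}K_N(\tau)\,d\tau.
\]
By \eqref{eqn:LH}, we have that $K_N(\tau)\ll N(1+|\tau|)^{-2}+N^{1/2}T^{\epsilon}(1+|\tau|/T)$. We estimate the contribution of the first term trivially, and that of the second by the Cauchy--Schwarz inequality and Plancherel's theorem. The result is
\[
\int_U|f|\lesssim(N|U|+N^{1/2}|U|^{1/2})R^{1/2}N^{-\sigma}\ll R^{1/2}|U|^{\sigma}.
\]

Let $p=1/(1-\sigma)\leq4$. Taking $U$ to be a level set, we find that the set of $u\in[-1,1]$ with $|f(u)|\geq\lambda$ has measure $\lesssim(R^{1/2}/\lambda)^p+T^{-2}$. Since $|f|\leq R\ll T$, summing over dyadic $\lambda$ yields $\int_{-1}^1|f|^4\lesssim R^{4-p/2}$. Finally, $E(W)\ll\int_{-1}^1(1-|u|)|f(u)|^4\,du$, because the Fourier transform of the weight is nonnegative on $\R$ and is $\gg1$ on $[-1,1]$.
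\end{proof}

\section{Proof of Theorem \ref{thm:ZDE}}
\label{sec:proofZDE}

For a $T^{\epsilon}$-separated set $W\subseteq[0,T]$ and $1\leq N\leq T$, define the Hermitian matrices
\[
G_N=(K_N(t-t'))_{t,t'\in W},\qquad B_N=(K_N^*(t-t'))_{t,t'\in W}.
\]
Up to negligible entries, $G_N-B_N$ is $N\int w$ times the identity matrix. We write $\|\cdot\|_p$ for the Schatten $p$-norm of a matrix.

\subsection{An upper bound for a cubic trace}

\begin{proposition}
\label{prop:trace}
If $W$ is nonempty and $1\leq N_3\leq N_1=N_2\leq T$, then
\[
\tr(B_{N_1}B_{N_2}B_{N_3})\lesssim T^2R+T^{3/2}N_1^{1/2}R^{3/2}+T(N_1N_3RE(W))^{1/2}.
\]
\end{proposition}

\begin{proof}
Fix a smooth $\varphi\geq0$ supported in $[\frac12,2]$ such that $\sum_M\varphi(m/M)=1$ for $m\geq1$, where $M$ runs over $1,2,4,\ldots$. Fix a smooth $\chi$ with compact support in $(0,\infty)$ that equals one on $[\frac14,6]$. Write $w(z)=\int\widetilde{w}(\tau)z^{-i\tau}\,d\tau$, where $\widetilde{w}$ decays rapidly. For $|t|\leq T$, the terms $I_m(t)$ with $|m|>T^{1+\epsilon}/N$ have a negligible sum. In the other terms, we substitute $y=|m|x$. Up to a negligible error, $K_N^*(t)$ then equals
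\[
\sum_{\pm}\sum_{M\leq2T^{1+\epsilon}/N}\int_{|\tau|\leq T^{\epsilon}}\widetilde{w}(\tau)N^{i\tau}\kappa_M(t-\tau)\int\chi\Big(\frac{y}{MN}\Big)y^{i(t-\tau)}e(\pm y)\,dy\,d\tau,
\]
where $\kappa_M(t)=\sum_m\varphi(m/M)m^{-1-it}$. We apply this to each of the three factors, reading indices modulo $3$. It suffices to bound
\begin{equation}
\label{eqn:triple}
\int_{\R^3}\Theta(y)e(s(y))\prod_{j=1}^3\chi\Big(\frac{y_j}{H_j}\Big)y_j^{-i\tau_j}\,dy,
\end{equation}
where $H_j=M_jN_j\lesssim T$, $|\tau_j|\leq T^{\epsilon}$, $s(y)=\pm y_1\pm y_2\pm y_3$ for some choice of signs, and
\[
\Theta(y)=\sum_{t_1,t_2,t_3\in W}\prod_{j=1}^3\kappa_{M_j}(t_j-t_{j+1}-\tau_j)\,y_j^{i(t_j-t_{j+1})}.
\]

As in \cite{GM}, we use the fact that $\Theta$ is constant on rays from the origin. Integration by parts along each ray shows that the rays on which $|s(y)|>T^{2\epsilon}$ throughout the support make a negligible contribution. Hence \eqref{eqn:triple} is $O(1+\int_{\Sigma}|\Theta|)$, where $\Sigma$ is the set on which $y_j\asymp H_j$ for all $j$ and $s(y)\ll T^{2\epsilon}$.

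Let $V_j$ be the matrix whose $(t,m)$ entry is $(\varphi(m/M_j)/m)^{1/2}m^{-it}$. Define the diagonal unitary matrices $U_j=\mathrm{diag}(m^{i\tau_j})$ and $Z(u)=\mathrm{diag}(e^{itu})$, and put $A_j(u)=V_j^*Z(u)V_{j+1}$. With $u_j=\log(y_{j+1}/y_j)$, cyclicity of the trace and H\"older's inequality for Schatten norms give
\[
|\Theta(y)|=|\tr(U_1A_1(u_1)U_2A_2(u_2)U_3A_3(u_3))|\leq\|A_1(u_1)\|_2\|A_2(u_2)\|_4\|A_3(u_3)\|_4.
\]
On $\Sigma$, the variable $y_{j+2}$ is confined to an interval of length $\lesssim1$ once $y_j$ and $y_{j+1}$ are fixed. Therefore,
\begin{equation}
\label{eqn:slab}
\int_{\Sigma}\|A_j(u_j)\|_p^p\,dy\lesssim H_jH_{j+1}\sup_I\int_I\|A_j(u)\|_p^p\,du,
\end{equation}
where $I$ runs over the intervals of length one.

If we apply \eqref{eqn:L2} to each entry, then we obtain $\int_I\|A_1(u)\|_2^2\,du\ll R$. Next,
\[
\|A_j(u)\|_4^4=\sum_{t_1,t_2,t_3,t_4\in W}e^{iu(t_1-t_2+t_3-t_4)}\kappa_{M_{j+1}}(t_1-t_2)\kappa_{M_j}(t_2-t_3)\kappa_{M_{j+1}}(t_3-t_4)\kappa_{M_j}(t_4-t_1).
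\]
After we majorize $\mathbf{1}_I$ as in the proof of \eqref{eqn:L2}, only the quadruples counted by $E(W)$ remain. For these, $t_1=t_2$ if and only if $t_3=t_4$, and $t_2=t_3$ if and only if $t_4=t_1$. We have that $\kappa_M(0)\ll1$, and \eqref{eqn:LH} gives $\kappa_M(t-t')\lesssim M^{-1/2}$ for distinct $t,t'\in W$. Thus
\[
\int_I\|A_j(u)\|_4^4\,du\lesssim R+\frac{R^2}{M_j}+\frac{R^2}{M_{j+1}}+\frac{E(W)}{M_jM_{j+1}}.
\]
It follows that \eqref{eqn:slab} is $\lesssim T^2R$ when $(j,p)=(1,2)$, and that it is $\lesssim T^2R+TN_1R^2+N_1N_3E(W)$ when $p=4$ and $j\in\{2,3\}$. H\"older's inequality on $\Sigma$ with exponents $2,4,4$ finishes the proof.
\end{proof}

\subsection{A lower bound and the choice of lengths}

Set $\theta=2-2\sigma\in[\frac12,2-\sqrt2]$, and define
\[
\Delta=2-\theta+\theta^2,\qquad d=\frac{3\theta^2}{\Delta},\qquad N_1=T^{3\theta/\Delta},\qquad N_3=T^{3(1-\theta)/\Delta}.
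\]
Then $d=A(\sigma)(1-\sigma)$ and $N_1^{\theta}=T^d$. The range of $\theta$ ensures that $1\leq N_3\leq N_1\leq T$.

Let $W$ be as in Lemma \ref{lem:detect}. At the cost of a factor $O(\log T)$ in $|W|$, we pass to a subset on which $|D_{N_3}(t)|\asymp V$ for some $V\gtrsim N_3^{\sigma}$, and on which the arguments of $D_{N_1}(t)$ and $D_{N_3}(t)$ each lie in a fixed arc of length $\pi/4$. Write $R=T^{d+\xi}$. It suffices to prove that $\xi\ll\epsilon$, so we may assume that $\xi$ exceeds a large absolute multiple of $\epsilon$.

Let $v_N=(D_N(t))_{t\in W}$. For every vector $z$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eqn:gram}
z^*G_Nz\geq\sum_{N<n\leq2N}\Big|\sum_{t\in W}\overline{z_t}\,n^{it}\Big|^2\geq\frac{|z^*v_N|^2}{2N}.
\end{equation}
Put $v=v_{N_3}$, so that $\|v\|^2\asymp RV^2$ and $|v^*v_{N_1}|\gtrsim RVN_1^{\sigma}$. By \eqref{eqn:gram}, we have that $v^*G_{N_1}v\gtrsim R^2V^2N_1^{1-\theta}$. Also, $v^*(G_{N_1}-B_{N_1})v\ll RV^2N_1$, which is smaller by a factor of $T^{\xi}$ because $R=T^{\xi}N_1^{\theta}$. Hence $v^*B_{N_1}v\gtrsim R^2V^2N_1^{1-\theta}$, and so
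\[
\|B_{N_1}v\|^2\gtrsim R^3V^2N_1^{2-2\theta}.
\]
We now apply \eqref{eqn:gram} with $N=N_3$ to each column of $B_{N_1}$ and sum, obtaining
\[
\tr(B_{N_1}G_{N_3}B_{N_1})\geq\frac{\|B_{N_1}v\|^2}{2N_3}\gtrsim R^3N_1^{2-2\theta}N_3^{1-\theta}.
\]
On the other hand,
\[
\tr(B_{N_1}G_{N_3}B_{N_1})=\tr(B_{N_1}B_{N_1}B_{N_3})+O(N_3\|B_{N_1}\|_2^2+1),
\]
and $\|B_{N_1}\|_2^2\lesssim N_1R^2$ by \eqref{eqn:LH}. Propositions \ref{prop:energy} and \ref{prop:trace} therefore imply that
\begin{equation}
\label{eqn:final}
R^3N_1^{2-2\theta}N_3^{1-\theta}\lesssim N_1N_3R^2+T^2R+T^{3/2}N_1^{1/2}R^{3/2}+T(N_1N_3)^{1/2}R^{(5-1/\theta)/2}.
\end{equation}

If we replace $R$ with $T^d$, then the left side of \eqref{eqn:final} becomes $T^{(3+6\theta^2)/\Delta}$. The four terms on the right become $T^{a/\Delta}$, where $a$ equals
\[
3+6\theta^2,\qquad4-2\theta+5\theta^2,\qquad3+6\theta^2,\qquad\tfrac12(7-5\theta+17\theta^2),
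\]
respectively. All four values are at most $3+6\theta^2$, since $\theta^2+2\theta\geq1$ and $5\theta(1-\theta)\geq1$ in our range. Every power of $R$ on the right side of \eqref{eqn:final} has exponent at most $2$, so $T^{3\xi}\lesssim T^{2\xi}$. We conclude that $\xi\ll\epsilon$ and $N(\sigma,T)\lesssim T^d$. Theorem \ref{thm:ZDE} follows upon rescaling $\epsilon$.\qed

\end{document}
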